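\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\TT}{\mathbf{T}}
\renewcommand{\AA}{\mathbf{A}}
\newcommand{\Qlbar}{\overline{\QQ}_\ell}
\newcommand{\Qtbar}{\overline{\QQ}_3}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\LG}{{}^L G}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\PSO}{PSO}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
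\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\std}{std}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{conjecture}[definition]{Conjecture}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}

\begin{document}

\title{Galois representations for trialitarian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be the definite simply connected group of type ${}^3D_4$ attached to a cyclic cubic extension $F/E$ of totally real fields. The Buzzard--Gee conjecture predicts that automorphic representations of $G$ have Galois representations into $\PSO_8\rtimes\Gal(F/E)$. Base change supplies a candidate, but at the primes inert in $F$ it identifies only the cube of Frobenius, which in general leaves three possible conjugacy classes.

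We remove this ambiguity for $3$-adic coefficients. Under local hypotheses of the usual kind, and assuming large residual image, we show that Frobenius matches the Satake parameter at every unramified prime. The proof combines a congruence modulo $3$, coming from Smith theory, with Taylor--Wiles patching. We also show that infinitely many automorphic representations satisfy the hypotheses, for every $F/E$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\subsection*{Background}
Buzzard and Gee \cite{BG} conjecture that an $L$-algebraic automorphic representation of a reductive group has $\ell$-adic Galois representations valued in the $L$-group. For groups that are compact at infinity the prediction goes back to Gross \cite{Gross}. Transfer to general linear groups often yields a weaker statement, and the problem is then to recover what the transfer forgets. For instance, Patrikis \cite{Pat} attached projective representations to non-paritious Hilbert modular forms, and Demb\'el\'e, Loeffler and Pacetti \cite{DLP} lifted them to the $L$-group of a subgroup $G^*\subseteq\Res_{F/E}\GL_2$. Kret and Shin \cite{KS1,KS2} used Shimura varieties to treat $\operatorname{GSp}_{2n}$ and $\operatorname{GSO}_{2n}$ in the presence of a Steinberg component, and to remove the outer automorphism ambiguity for $\SO_{2n}$.

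These results leave out the \emph{trialitarian} forms of $D_4$. As in \cite{DLP}, the Galois group permutes isomorphic pieces of the Dynkin diagram, but now the pieces are joined at a vertex. The three $8$-dimensional representations of the dual group are defined only over a cubic extension $F$ of the base field $E$, and so are the Shimura varieties corresponding to them. At a place $v$ inert in $F$, they see only the cube of the Satake parameter $s_v$. Cubing is generically three-to-one on the relevant conjugacy classes. So Frobenius is left undetermined at two thirds of the primes.

In \cite{DLP} a representation is also extended from a subgroup of finite index, and Frobenius at a given prime is identified by choosing the auxiliary field so that the prime splits. That device is not available here, since $F$ is part of the definition of the group. To our knowledge, Frobenius at the inert primes has not previously been identified for any automorphic representation with full trialitarian monodromy.

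\subsection*{Goals of this article}
Let $G$ be the definite simply connected group of type ${}^3D_4$ attached to $F/E$. We consider automorphic representations $\pi$ of $G$ which have trivial central character, have a Steinberg component at a place $w$ split in $F$, and whose weight is fixed by no nontrivial diagram automorphism. We call these \emph{good}. The last two conditions are the analogues of the hypotheses (St) and (std-reg) of \cite{KS2}.

\begin{enumerate}
\item As a preliminary, we attach to each good $\pi$ and each $\ell$ a de Rham representation $r_\pi:\Gamma_E\to\LG(\Qlbar)$ with Zariski dense image. It matches $s_v$ at split places, and matches it after cubing at inert places (Theorem \ref{thm:weak}). This step assembles known results.

\item Our main result is that, for $\ell=3$ and $w\nmid 3$, if $r_\pi$ has large residual image then
\[ r_\pi(\Frob_v)^{\mathrm{ss}}\ \text{ is conjugate to }\ s_v \]
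at \emph{every} unramified place $v\nmid3$ (Theorem \ref{thm:main}). This proves the $3$-adic Buzzard--Gee conjecture for $\pi$, in the form of Conjecture \ref{conj}.

\item We show that for every $F/E$ the main result applies to infinitely many $\pi$ (Proposition \ref{prop:examples}).
\end{enumerate}

We have not been able to remove the ambiguity at all inert places when $\ell\neq3$; Remark \ref{rem:otherl} gives a partial result. Like \cite{KS1,KS2}, we use Arthur's classification \cite{Arthur}, and our results rest on whatever that work assumes.

The prime $3$ is special for the following reason. The three candidates for Frobenius form an orbit of the group scheme $\mu_3$. They agree modulo $\sqrt{-3}$, but away from a divisor they are distinct modulo $3$. We use Smith theory to show that Frobenius and the Satake parameter agree modulo $3$ as \emph{operators} on automorphic forms, with no nilpotent error. A wrong candidate is therefore confined, modulo $3$, to that divisor. Patching shows that no family of automorphic forms of full dimension can be so confined.

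The use of Smith theory for Hecke algebras is due to Treumann and Venkatesh \cite{TV}. Our congruence is an elementary number field counterpart of Feng's computation with excursion operators \cite{Feng}. Playing off the three copies of $\SO_8$ against each other is the idea behind \cite{CG}. The patching method is that of \cite{TW,Kisin}, adapted to reductive groups as in \cite{BHKT}.

Section \ref{sect:lgroups} describes the $L$-group and computes the ambiguity. Section \ref{sect:forms} concerns automorphic forms and base change. In Section \ref{sect:galois} we construct $r_\pi$ and state the main theorem. The congruence is proved in Section \ref{sect:smith}, and the main theorem in Section \ref{sect:patching}. Section \ref{sect:examples} provides examples.

\subsection*{Notation}
\begin{itemize}
\item $E$ is a totally real field and $F/E$ is a cyclic cubic extension. The words \emph{split} and \emph{inert} refer to $F/E$. All real places are split.
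\item $\Gamma_E$ and $\Gamma_F$ are the absolute Galois groups, and $\AA_E^\infty$ is the ring of finite ad\`eles.
\item $q_v$ is the size of the residue field at $v$, and $\Frob_v$ is a geometric Frobenius.
\item We fix an isomorphism $\iota:\CC\to\Qlbar$ and usually suppress it.
\item The symbol $\sim$ denotes conjugacy under $\hat G$, and $g^{\mathrm{ss}}$ is the semisimple part of $g$.
\end{itemize}

\section{L-groups}\label{sect:lgroups}

\subsection{The group $G$}
The spin group of the norm form of the definite octonion algebra over $E$ has a triality automorphism of order $3$, whose fixed group is the automorphism group of the octonions. Let $G$ be its twist by $F/E$, and $Z$ the centre of $G$. Then $G$ is compact at all real places and quasi-split at all finite places, and it is unramified wherever $F/E$ is. Over $F$ it has three isogenies onto the special orthogonal group of the norm form, and $Z_F\cong\mu_2^2$.

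The dual group is $\hat G=\PSO_8$, and we use the finite form $\LG=\hat G\rtimes\Gal(F/E)$ of the $L$-group. We regard it as a group scheme over $\ZZ$. Let $\hat T\subset\hat G$ be the pinned maximal torus and $W$ its Weyl group. We write $\ad$ for the $28$-dimensional representation of $\LG$ on the Lie algebra $\fg$ of $\hat G$; it has determinant $1$. We write $\std_1,\std_2,\std_3$ for the $8$-dimensional representations of $\Spin_8$. Their characteristic polynomials determine a semisimple class in $\Spin_8$, since $\Lambda^2\std_i=\ad$ is the remaining fundamental representation.

\subsection{The Buzzard--Gee conjecture}
Every automorphic representation $\pi$ of $G(\AA_E)$ is $L$-algebraic. We call a finite place $v$ \emph{unramified} if $F/E$ and $\pi$ are unramified there, and we write $s_v\in\hat G\rtimes\Frob_v$ for the Satake parameter. Following \cite{KS2}, we state the conjecture for semisimple parts.

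\begin{conjecture}[\cite{BG}]\label{conj}
There is a continuous homomorphism $r:\Gamma_E\to\LG(\Qlbar)$, lifting the projection to $\Gal(F/E)$, such that for almost all $v$ the representation $r$ is unramified at $v$ and $r(\Frob_v)^{\mathrm{ss}}\sim s_v$.
\end{conjecture}

\subsection{Cubing on twisted conjugacy classes}
Let $\theta$ be a generator of $\Gal(F/E)\subset\LG$. Define class functions on the coset $\hat G\theta$, over $\ZZ[1/2]$, by
\[ a(g)=\tr\ad(g)-1,\qquad b(g)=\tfrac12\bigl(1+a(g)^2-2a(g)-\tr\ad(g^2)\bigr),\qquad B=a^2-b. \]

\begin{lemma}\label{lem:cube}
The function $B$ is not identically zero on $\hat G\theta$ in characteristic $3$. Suppose that $g,s\in\hat G(\Qlbar)\theta$ satisfy $(g^3)^{\mathrm{ss}}\sim(s^3)^{\mathrm{ss}}$, and put $\delta=a(g)-a(s)$. Then
\begin{equation}\label{eq:cubic}
\delta\,\bigl(\delta^2-3a(g)\delta+3B(g)\bigr)=0,
\end{equation}
and $\delta=0$ if and only if $g^{\mathrm{ss}}\sim s^{\mathrm{ss}}$.
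\end{lemma}

\begin{proof}
The map $t\mapsto t\theta$ identifies the semisimple classes in $\hat G\theta$ with the $W^\theta$-orbits on $\hat T_\theta=\hat T/(1-\theta)\hat T$ \cite[\S6]{Borel}. The character group of $\hat T_\theta$ is $X^*(\hat T)^\theta$. It is generated by the six $\theta$-fixed roots, which we write as $x_1^{\pm1},x_2^{\pm1},x_3^{\pm1}$ with $x_1x_2x_3=1$. The group $W^\theta=S_3\times\{\pm1\}$ permutes and inverts the $x_i$.

The automorphism $\theta$ acts trivially on the six fixed root spaces, and has trace $1$ on the Cartan subalgebra. So with $e_1=\sum x_i$ and $e_2=\sum x_i^{-1}$ we find
\begin{equation}\label{eq:ab}
a(t\theta)=e_1+e_2,\qquad b(t\theta)=e_1e_2.
\end{equation}
Thus $a$ and $b$ generate the invariants of $W^\theta$, and $B\equiv(e_1-e_2)^2\not\equiv0\pmod 3$.

The cube of $t\theta$ is the norm $t\,\theta(t)\,\theta^2(t)$. It lies in the maximal torus $\hat T^\theta$ of the subgroup $G_2$, whose Weyl group is $W^\theta$. Two elements of this torus that are conjugate in $\hat G$ are conjugate in $G_2$. Indeed, their lifts to $G_2\subset\Spin_8$ are conjugate up to a central element, which is killed by some $\std_i$; and the characteristic polynomial on $\std_i$ determines a semisimple class of $G_2$.

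On the norm of $t$, the roots take the values $x_i^{\pm3}$ and $x_i/x_j$. So the kernel of the norm on $\hat T_\theta$ is the group $\mu_3$ defined by $x_1=x_2=x_3$. If $g$ has coordinates $(e_1,e_2)$, it follows that $s$ has coordinates $(\omega e_1,\omega^{-1}e_2)$ with $\omega^3=1$. In particular $b(s)=b(g)$, which gives the last assertion. If $\omega\neq1$ then
\begin{equation}\label{eq:quad}
a(s)^2+a(s)a(g)+a(g)^2-3b(g)=0 ,
\end{equation}
and substituting $a(s)=a(g)-\delta$ gives \eqref{eq:cubic}.
\end{proof}

\section{Automorphic forms}\label{sect:forms}

\subsection{Weights}
At a real place, an automorphic representation of $G(\AA_E)$ or $G(\AA_F)$ is finite-dimensional. Let $m_1,m_2,m_3$ be the labels of its highest weight at the three outer vertices of the Dynkin diagram. We say the weight is \emph{asymmetric} if $m_1,m_2,m_3$ are distinct at every real place.

The eigenvalues of the infinitesimal character on $\std_i$ have the form $\pm c_1,\dots,\pm c_4$, with $c_1>c_2>c_3>c_4=|m_j-m_k|/2$ and $\{i,j,k\}=\{1,2,3\}$. So asymmetry means that these eigenvalues are distinct and nonzero for each $i$.

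We fix from now on a split finite place $w$ of $E$.

\begin{definition}
An automorphic representation $\pi$ of $G(\AA_E)$ is \emph{good} if its central character is trivial, its weight is asymmetric, and $\pi_w$ is the Steinberg representation.
\end{definition}

Let $P$ run over the parahoric subgroups of $G(E_w)$ containing a fixed Iwahori subgroup, and let $d(P)$ be the semisimple rank of the reductive quotient of $P$. By a theorem of Casselman (see \cite{Kottwitz}), a nontrivial irreducible unitary representation $\pi_w$ satisfies
\begin{equation}\label{eq:EP}
\sum_P(-1)^{d(P)}\dim\pi_w^P=\begin{cases}1&\text{if $\pi_w$ is Steinberg,}\\0&\text{otherwise.}\end{cases}
\end{equation}
By strong approximation, the trivial representation is not a local component of any automorphic representation of asymmetric weight.

\subsection{Base change}

\begin{proposition}[Labesse]\label{prop:BC}
Let $\pi$ be good. There is an automorphic representation $\Pi$ of $G(\AA_F)$ with the following properties, where $u$ denotes a place of $F$ above $v$.
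\begin{enumerate}[(i)]
\item If $v$ is split, then $\Pi_u\cong\pi_v$.
\item If $v$ is inert and unramified, then $\Pi_u$ is unramified with Satake parameter $s_v^3$.
\item At each remaining place, the level of $\Pi_u$ is bounded in terms of the level of $\pi_v$.
\end{enumerate}
\end{proposition}

\begin{proof}
We recall how this follows from \cite{Labesse}. Choose associated test functions $f=\prod f_v$ on $G(\AA_E)$ and $\phi=\prod\phi_v$ on $G(\AA_F)$ as follows.
\begin{itemize}
\item At split places, $\phi_v$ is a product of three functions whose convolution is $f_v$. Here $f_v$ is arbitrary if $v\neq w$, and $f_w$ is the Euler--Poincar\'e function, whose trace is the left side of \eqref{eq:EP}.
\item At the places in (ii), $\phi_v$ is spherical and $f_v$ is its image under base change. These are associated by the fundamental lemma.
\item At the places in (iii), $f_v$ is the idempotent of a small compact open subgroup with nonzero invariants in $\pi_v$. It has an associated function $\phi_v$, since elements near $1$ are norms \cite[Ch.~3]{Labesse}.
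\end{itemize}
The group $G$ is anisotropic over $F$, so all terms in both trace formulae are elliptic. It is simply connected, so the function $f_w$ stabilises them. By \cite[Th\'eor\`eme 4.3.4]{Labesse}, the trace of $f$ and the twisted trace of $\phi$ are nonzero constant multiples of the same stable distribution on the quasi-split form of $G$.

Now apply linear independence of characters at the split places other than $w$, and at the places in (ii). On the side of $f$, the coefficient of the character defined by $\pi$ is a sum of non-negative terms, one of which is positive. So some $\Pi$ on the twisted side has the same character. Its components above $w$ are Steinberg by \eqref{eq:EP}, and (iii) holds because $\Pi(\phi_v)\neq0$.
\end{proof}

By (i), $\Pi$ has asymmetric weight and trivial central character.

\subsection{Integral forms}\label{sect:integral}
Here $\ell=3$ and $w\nmid 3$. Fix an asymmetric weight with trivial central character. Let $\cO$ be the ring of integers of a sufficiently large finite extension of $\QQ_3$, with uniformiser $\varpi$ and residue field $k$. Let $V$ be an $\cO$-lattice in the algebraic representation of this weight.

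Let $S$ be a finite set of finite places containing $w$, the places above $3$, and those ramified in $F$. Let $K=\prod K_v$ be a compact open subgroup which is hyperspecial outside $S$. We always take its component $K_3$ at $3$ so small that it acts trivially on $V/3$ and has torsion-free image in the adjoint group. Put
\[ M(K)=\bigl\{f:G(E)Z(\AA_E^\infty)\backslash G(\AA_E^\infty)\to V\ :\ f(g\kappa)=\kappa_3^{-1}f(g)\text{ for }\kappa\in K\bigr\}. \]
Then $M(K)\otimes\Qtbar$ is the sum of the $K$-invariants of the automorphic representations with the given weight and trivial central character. Its \emph{Steinberg part} is the contribution of the good ones. Let $C(K)$ be the space of $\FF_3$-valued functions on $G(E)Z(\AA_E^\infty)\backslash G(\AA_E^\infty)/K$. By the choice of $K_3$, we have
\begin{equation}\label{eq:mod3}
M(K)/3=C(K)\otimes_{\FF_3}V/3,
\end{equation}
compatibly with Hecke operators away from $3$. The same definitions apply over $F$.

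Let $\cH$ be the tensor product of the spherical Hecke algebras over $\ZZ_3$ at the \emph{split} places outside $S$. The Satake isomorphism identifies each factor with $\ZZ_3[\hat G]^{\hat G}$; no square roots occur, as $G$ is simply connected. For any $v\notin S$, let $T_v$ be the spherical Hecke operator with eigenvalue $\tr\ad(s_v)$. We define $T_u$ in the same way for places $u$ of $F$.

\section{Galois representations}\label{sect:galois}

\subsection{Representations over $F$}
Let $\tau$ be an automorphic representation of the definite group $\SO_8$ over $F$, whose infinitesimal characters have eight distinct eigenvalues. We use the following known facts.

By \cite{Arthur,Taibi}, $\tau$ has an Arthur parameter, built from self-dual cuspidal representations of general linear groups. These are regular algebraic up to twist. Hence they are tempered, and have de Rham Galois representations satisfying local--global compatibility at all finite places \cite{BLGGT,Car1,Car2}. This gives a semisimple representation $\rho_\tau:\Gamma_F\to\SO_8(\Qlbar)$, the orthogonality being \cite{BC}. If the Arthur parameter is a single cuspidal representation of $\GL_8$, then every $\tau_u$ lies in the corresponding tempered $L$-packet. In that case the semisimplified Weil--Deligne representation of $\rho_\tau$ at $u$ is the one given by the cuspidal support of $\tau_u$ \cite{Xu2}.

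\begin{proposition}\label{prop:overF}
Let $\Pi$ be an automorphic representation of $G(\AA_F)$ with trivial central character and asymmetric weight. There is a semisimple $28$-dimensional representation $V_\Pi$ of $\Gamma_F$ on which $\Frob_u$ has trace $\tr\ad(s_u)$, for almost all $u$.

Suppose that $V_\Pi$ is irreducible, or that $\Pi$ has a Steinberg component. Then $V_\Pi=\ad\rho_\Pi$ for a homomorphism $\rho_\Pi:\Gamma_F\to\hat G(\Qlbar)$ with Zariski dense image, which has the following properties.
\begin{enumerate}[(i)]
\item Let $u\nmid\ell$, and let $\Pi_u$ be a subquotient of a principal series with parameter $\varphi:W_{F_u}\to\hat T$. Then $\rho_\Pi(y)^{\mathrm{ss}}\sim\varphi(y)$ for all $y\in W_{F_u}$. If $\Pi_u$ is unramified, so is $\rho_\Pi$.
\item At each finite $u$, the representation $\rho_\Pi$ becomes semistable over an extension of $F_u$ depending only on the level of $\Pi_u$. The Hodge--Tate weights of $V_\Pi$ depend only on the weight of $\Pi$.
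\end{enumerate}
\end{proposition}

\begin{proof}
Since $\mu_2^2$ satisfies the Hasse principle, $G(F)Z(\AA_F)\backslash G(\AA_F)$ embeds in the automorphic quotient of the adjoint group. So $\Pi$ occurs in the restriction of an automorphic representation $\Pi'$ of that group. Restrict $\Pi'$ to the three intermediate groups $\SO_8$, and choose constituents $\tau_1,\tau_2,\tau_3$ whose restrictions contain $\Pi$. Put $\rho_i=\rho_{\tau_i}$. At almost all places $\rho_i$ matches $\std_i$ of the Satake parameter of $\Pi'$, which lies in $\Spin_8$. Hence $V_\Pi=\Lambda^2\rho_i$ is independent of $i$ and has the stated traces.

We claim that the Lie algebra $\mathfrak h$ of the algebraic monodromy group of $\rho_1$ is $\mathfrak{so}_8$. If $V_\Pi$ is irreducible this is clear, because $\mathfrak h$ is a nonzero subrepresentation of $V_\Pi$. If $\Pi_u$ is Steinberg, then the Arthur parameter of $\tau_1$ is generic and its monodromy at $u$ has Jordan type $(7,1)$ \cite[\S6 and Appendix B]{KS2}. So $\mathfrak h$ is reductive and contains a regular nilpotent element. A proper subalgebra of this kind lies in one of the three classes of $\mathfrak{so}_7$ \cite{SS}, and so kills a vector in some $\std_i$. The Hodge--Tate cocharacters would then have a zero weight on $\std_i$, contrary to asymmetry. This proves the claim. It follows that all three $\rho_i$ are irreducible, so all three Arthur parameters are cuspidal.

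Let $\mathcal G\subset\SO_8^3$ be the Zariski closure of the image of $(\rho_1,\rho_2,\rho_3)$. By Chebotarev's theorem, each element of $\mathcal G$ has the same three characteristic polynomials as some element of $\Spin_8$. So the kernel of the first projection $\mathcal G\to\SO_8$ consists of elements with semisimple part $(1,1,1)$ or $(1,-1,-1)$. As $\mathcal G$ is reductive, this kernel has order at most $2$. We thus have a surjection $j=(j_1,j_2,j_3):\Spin_8\to\mathcal G^0$ with $j_1=\std_1$.

Let $z$ generate the kernel of $\std_1$, and let $o$ be the diagram involution that preserves the class of $\std_1$. For $t$ in the maximal torus, $j(t)$ has the characteristic polynomials of one of $t$, $o(t)$, $zt$, $zo(t)$. Each alternative is a closed condition, so one of them holds for all $t$, and $t=1$ excludes the last two. Replacing $j$ by $j\circ o$ if necessary, we have $j_i\cong\std_i$ for all $i$. Then $j$ is injective and its image contains $(1,-1,-1)$, so it is an isomorphism onto $\mathcal G$. Let $\rho_\Pi$ be the projection to $\hat G$ of $j^{-1}\circ(\rho_1,\rho_2,\rho_3)$.

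In the situation of (i), $\Pi'_u$ is a subquotient of a principal series whose parameter lifts $\varphi$. The first assertion follows from local--global compatibility for the three $\rho_i$. If $\Pi_u$ is unramified, then $\varphi$ is unramified, and it is bounded because $\Pi_u$ is tempered; so the monodromy operator vanishes too. For (ii), a bound on the level of $\Pi_u$ confines $\tau_{1,u}$ to finitely many Bernstein components, and hence $\rho_1$ to finitely many inertial types.
\end{proof}

\subsection{Descent to $E$}

\begin{theorem}\label{thm:weak}
Let $\pi$ be good, and let $\ell$ be any prime. There is a de Rham representation $r_\pi:\Gamma_E\to\LG(\Qlbar)$ with Zariski dense image, lifting the projection to $\Gal(F/E)$, with the following property. At each unramified place $v\nmid\ell$ it is unramified, and
\[ r_\pi(\Frob_v)^{\mathrm{ss}}\sim s_v\ \text{ if $v$ is split},\qquad r_\pi(\Frob_v^3)^{\mathrm{ss}}\sim s_v^3\ \text{ if $v$ is inert}. \]
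\end{theorem}

\begin{proof}
Let $\rho=\rho_\Pi$, with $\Pi$ as in Proposition \ref{prop:BC}. Let $\gamma\in\Gamma_E$ have image $\theta\neq1$ in $\Gal(F/E)$. Part (i) of that proposition and Chebotarev's theorem show that $\rho(\gamma y\gamma^{-1})$ and $\theta(\rho(y))$ have conjugate semisimple parts, for all $y\in\Gamma_F$. The Zariski closure of the set of these pairs is therefore a proper subgroup of $\hat G\times\hat G$, which surjects onto both factors. As $\hat G$ is simple, it is the graph of an automorphism. This automorphism preserves all semisimple classes, so it is conjugation by some $g\in\hat G$.

Thus $g\theta$ conjugates $\rho(y)$ to $\rho(\gamma y\gamma^{-1})$. The image of $\rho$ has trivial centraliser, so $(g\theta)^3=\rho(\gamma^3)$, and $r_\pi(\gamma)=g\theta$ defines the unique extension of $\rho$. The local properties follow from Propositions \ref{prop:BC} and \ref{prop:overF}.
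\end{proof}

\subsection{The main theorem}
Now let $\ell=3$. After conjugation, $r_\pi$ takes values in $\LG(\cO)$ for some $\cO$; let $\bar r$ be its reduction. In characteristic $3$ the Lie algebra $\fg$ is simple and self-dual.

\begin{definition}\label{def:large}
We say $\bar r$ is \emph{large} if the group $H=\bar r(\Gamma_{F(\mu_{3^\infty})})$ satisfies the following conditions.
\begin{enumerate}[(i)]
\item The $H$-module $\fg$ is absolutely irreducible, $H^1(H,\fg)=0$, and $\Hom_H(\Lambda^2\fg,\fg)$ is spanned by the bracket.
\item There is a semisimple $t\in H$ whose centraliser in $\Aut(\hat G)$ is a maximal torus.
\end{enumerate}
\end{definition}

These conditions hold if $H$ is a group of Lie type $D_4$, possibly twisted, over a sufficiently large field; see Section \ref{sect:examples}.

\begin{theorem}\label{thm:main}
Let $\pi$ be good, with $w\nmid3$, and let $\ell=3$. Suppose that $\bar r$ is large. Then
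\[ r_\pi(\Frob_v)^{\mathrm{ss}}\sim s_v \]
for every unramified place $v\nmid3$. In particular, Conjecture \ref{conj} holds for $\pi$ and $\iota$.
\end{theorem}

\begin{remark}\label{rem:otherl}
For general $\ell$, let $L\subset\Qlbar$ be the closed subfield generated by the unramified Hecke eigenvalues of $\pi$. The representation $\ad r_\pi$ is the only extension of $V_\Pi$ with determinant $1$, so its traces lie in $L$. By \eqref{eq:quad}, it follows that $r_\pi(\Frob_v)^{\mathrm{ss}}\sim s_v$ at each unramified inert $v\nmid\ell$ for which $-3\bigl(a(s_v)^2-4b(s_v)\bigr)$ is not a square in $L$.
\end{remark}

In the next two sections we keep the hypotheses of Theorem \ref{thm:main}. We fix an unramified inert place $v\nmid3$ and a Frobenius element $\gamma\in\Gamma_E$ at $v$. We write $\sigma$ for the image of $\gamma$ in $\Gal(F/E)$, and $u$ for the place of $F$ above $v$.

\section{A congruence modulo 3}\label{sect:smith}

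Let $S\not\ni v$ and $K$ be as in \S\ref{sect:integral}, with $\pi^K\neq0$, and take the weight of $\pi$. Let $\fm\subset\cH$ be the maximal ideal determined by $\pi$. Recall that $\cH$ contains no operators at inert places.

\begin{proposition}\label{prop:congruence}
There is an element $h\in\cH$ such that:
\begin{enumerate}[(i)]
\item $h$ acts as $\tr\ad r_{\pi'}(\gamma)$ on every good $\pi'$ contributing to $M(K)_\fm$;
\item $h-T_v$ annihilates $M(K)_\fm/3$.
\end{enumerate}
\end{proposition}

If $\sigma$ acts on a commutative ring, we write $\Nm(x)=x\cdot\sigma x\cdot\sigma^2x$ and $\Tr(x)=x+\sigma x+\sigma^2x$. The map $\Nm$ is additive modulo the image of $\Tr$.

\subsection{Semilinear extensions}

\begin{lemma}\label{lem:semilinear}
Let $A$ be a finite local $\ZZ_3$-algebra with an action of $\langle\sigma\rangle$. Let $\rho:\Gamma_F\to\SL_{28}(A)$ be residually absolutely irreducible, with $\tr\rho(\gamma y\gamma^{-1})=\sigma(\tr\rho(y))$ for all $y$. Then there is a matrix $D\in\GL_{28}(A)$ such that
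\[ D\,\sigma(\rho(y))\,D^{-1}=\rho(\gamma y\gamma^{-1}),\qquad D\,\sigma(D)\,\sigma^2(D)=\rho(\gamma^3), \]
and such that $\det D$ maps to $1$ under every $\sigma$-invariant ring homomorphism out of $A$. It satisfies
\begin{equation}\label{eq:norm}
\tr\rho(\gamma^3)-\Nm(\tr D)\in\Tr(A).
\end{equation}
If $\sigma$ acts trivially on $A$, then $D$ is unique.
\end{lemma}

\begin{proof}
By Carayol's theorem \cite{Carayol}, some $D$ satisfies the first equation, and it is unique up to a scalar. The semilinear operator $\Phi=D\circ\sigma$ then satisfies $\Phi^3=c\,\rho(\gamma^3)$ with $c\in A^\times$. Since $\Phi$ commutes with $\Phi^3$ and with $\rho(\gamma^3)$, we have $\sigma c=c$. Hence $\Nm(c)=c^3$, while taking determinants gives $\Nm(\det D)=c^{28}$. So $c=\Nm(e)$ with $e=c^{-9}\det D$.

Replace $D$ by $e^{-1}D$. The second equation now holds. In terms of the old matrix, the new determinant is $\bigl(\Nm(\det D)/(\det D)^3\bigr)^9$, which has the required property. If $\sigma$ acts trivially, two solutions differ by a scalar $\lambda$ with $\lambda^3=\lambda^{28}=1$, so they are equal.

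Finally, $\tr\rho(\gamma^3)=\sum_{i,j,m}D_{ij}\,\sigma(D_{jm})\,\sigma^2(D_{mi})$. The automorphism $\sigma$ permutes the terms by rotating $(i,j,m)$. So modulo $\Tr(A)$ the sum is $\sum_i\Nm(D_{ii})\equiv\Nm(\tr D)$.
\end{proof}

When $\sigma$ acts trivially we write $d(A)=\tr D$. By uniqueness, this element is compatible with change of rings. For the representation $\ad r_{\pi'}|_{\Gamma_F}$ it equals $\tr\ad r_{\pi'}(\gamma)$.

\subsection{The Brauer homomorphism}
We recall what we need from \cite{TV}. Let $\cH_F=\cH^{\otimes3}$ be the Hecke algebra of $G$ at the places of $F$ above the split places outside $S$. Then $\sigma$ permutes the three factors. Let $\beta:\cH_F\to\cH$ be multiplication, and put $\fn=\beta^{-1}(\fm)$. Let $\cH_F^+$ and $\cH^+$ be obtained by adjoining the spherical Hecke algebras at $u$ and at $v$, and reducing modulo $3$.

At places outside $S$, the $\sigma$-fixed cosets of the hyperspecial subgroup over $F$ are exactly the cosets over $E$; at $v$ this is Lang's theorem. All other cosets lie in orbits of size $3$. Hence restriction of functions is a ring homomorphism
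\[ \Br:(\cH_F^+)^\sigma\to\cH^+ , \]
and it kills the image of $\Tr$. For the same reason, if $f$ is a $\sigma$-invariant $\FF_3$-valued automorphic form over $F$, and $f|_E$ is its restriction to $G(\AA_E^\infty)$, then
\begin{equation}\label{eq:brauer}
(Tf)|_E=\Br(T)(f|_E)\qquad\text{for }T\in(\cH_F^+)^\sigma .
\end{equation}

\begin{lemma}\label{lem:brauer}
We have $\Br(\Nm T)=\beta(T)$ for $T\in\cH_F/3$, and $\Br(T_u)=T_v$.
\end{lemma}

\begin{proof}
Both $\Br\circ\Nm$ and $\beta$ are ring homomorphisms. If $T$ lies in a single factor $\cH/3$, then $\Br(\Nm T)$ is the pointwise cube of the $\FF_3$-valued function $T$, which is $T$. This proves the first formula.

For the second, count $\sigma$-orbits in the sum defining the Satake transform, and note that $q_u=q_v^3\equiv q_v\pmod3$. We find that the Satake transform of $\Br(T)$ is obtained from that of $T$ by discarding the characters of $\hat T$ not fixed by $\sigma$. The transform of $T_u$ is $4$ plus the sum of the $24$ roots. So the transform of $\Br(T_u)$ is $4+e_1+e_2$. By \eqref{eq:ab}, this is congruent to the transform $1+e_1+e_2$ of $T_v$.
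\end{proof}

\begin{lemma}\label{lem:descend}
There is a $\sigma$-stable level $K_F$ over $F$, hyperspecial outside $S$, with the following property. If $T\in(\cH_F^+)^\sigma$ annihilates $C(K_F)_\fn$, then $\Br(T)$ annihilates $C(K)_\fm$.
\end{lemma}

\begin{proof}
We first check that the map of profinite sets
\[ G(E)Z(\AA_E^\infty)\backslash G(\AA_E^\infty)/K^S\longrightarrow G(F)Z(\AA_F^\infty)\backslash G(\AA_F^\infty)/K_F^S \]
is injective. Suppose that $g,g'\in G(\AA_E^\infty)$ and $g'=\alpha zg\kappa$, with $\alpha\in G(F)$, $\kappa\in K_F^S$, and $z$ central. We may take $z$ to be supported at $S$. Looking at a place of $S$, we see that $\alpha^{-1}\sigma(\alpha)\in Z(F)$. This group has order $4$, so after moving a central factor from $\alpha$ into $z$ and $\kappa$ we have $\alpha\in G(E)$. Then $z$ and $\kappa$ are fixed by $\sigma$, which proves injectivity.

Every open and closed subset of the source is therefore cut out by an open and closed subset of the target. We can take the latter to be $\sigma$-stable, by intersecting its translates. So if $K_F$ is small enough at $S$, every element of $C(K)$ is the restriction of an element of $C(K_F)^\sigma$.

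Choose $e\in\cH_F\smallsetminus\fn$ annihilating all the other localisations of $C(K_F)$. Then $T\cdot\Nm(e)$ annihilates $C(K_F)$. By \eqref{eq:brauer} and Lemma \ref{lem:brauer}, the operator $\Br(T)\beta(e)$ annihilates $C(K)$. Since $\beta(e)\notin\fm$, we are done.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:congruence}]
Let $A_F$ be the image of $\cH_F$ in $\End(C(K_F)_\fn)$, and $A_E$ the image of $\cH$ in $\End(C(K)_\fm)$. If $T\in\cH_F$ vanishes in $A_F$ then so does $\Nm T$. So by the last two lemmas, $\beta$ induces a $\sigma$-invariant homomorphism $A_F\to A_E$.

By \eqref{eq:mod3} over $F$, the ring $A_F$ is a quotient of the Hecke algebra of $M(K_F)_\fn$, formed with the base change of our weight. For each $\Pi$ contributing to this space, the reduction of $V_\Pi$ is a Galois conjugate of $\ad\bar r|_{\Gamma_F}$. So $V_\Pi$ is irreducible and Proposition \ref{prop:overF} applies. The places of $F$ above split places have density one, so Carayol's theorem gives a representation
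\[ \rho:\Gamma_F\to\SL_{28}(A_F) \]
whose Frobenius trace at any place $u'$ outside $S$ is the operator $T_{u'}$. In particular $\tr\rho(\gamma^3)=T_u$, and $\rho$ satisfies the hypotheses of Lemma \ref{lem:semilinear}.

Let $D$ be the matrix given by that lemma, and lift $\tr D$ to $h_1\in\cH_F$. By \eqref{eq:norm}, there is $h_2\in\cH_F$ such that $T_u-\Nm(h_1)-\Tr(h_2)$ annihilates $C(K_F)_\fn$. Applying $\Br$, we find that $T_v=\tr\beta(D)$ on $C(K)_\fm$. But $\beta(D)$ is the matrix of Lemma \ref{lem:semilinear} for $\beta\circ\rho$ over $A_E$, with the trivial action of $\sigma$. Therefore $T_v$ acts on $C(K)_\fm$ as $d(A_E)$.

Let $A'$ be the image of $\cH$ on the Steinberg part of $M(K)_\fm\otimes\Qtbar$. It also carries a representation of $\Gamma_F$ with the same Frobenius traces at split places, and $d(A')$ has the eigenvalues required in (i). The elements $d(A_E)$ and $d(A')$ have the same image in the common quotient $A_E\otimes_\cH A'$. So they lift to a single element $h\in\cH$. Assertion (ii) follows from \eqref{eq:mod3}.
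\end{proof}

\section{Proof of the main theorem}\label{sect:patching}

Fix $S$ and $K$ as above, with $K_w$ an Iwahori subgroup, and put $\Sigma=S\cup\{v\}$. Conjugate $\bar r$ so that the element $t$ of Definition \ref{def:large} lies in $\hat T(k)$.

\subsection{Deformation rings}

\begin{lemma}\label{lem:cocycle}
Let $c$ be a cocycle representing a nonzero class in $H^1(\Gamma_E,\fg)$ or $H^1(\Gamma_E,\fg(1))$. Then there are $y_0,y_1\in\Gamma_{F(\mu_{3^\infty})}$ with $\bar r(y_0)=\bar r(y_1)=t$ and $c(y_1)-c(y_0)\notin(t-1)\fg$.
\end{lemma}

\begin{proof}
Let $\Gamma'$ be the kernel of $\bar r$ on $\Gamma_{F(\mu_{3^\infty})}$. Since $H^0(H,\fg)=H^1(H,\fg)=0$, the restriction of $c$ to $\Gamma'$ is a nonzero $H$-equivariant homomorphism. Its image therefore spans $\fg$. Choose $y\in\Gamma'$ with $c(y)\notin(t-1)\fg$, let $y_0$ be any lift of $t$, and put $y_1=yy_0$.
\end{proof}

\begin{corollary}\label{cor:traces}
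The universal deformation ring of $\bar r$, with any finite set of ramified places, is topologically generated over $\cO$ by the elements $f(r(y))$ with $f\in\ZZ_3[\hat G]^{\hat G}$ and $y\in\Gamma_F$.
\end{corollary}

\begin{proof}
The map $\hat T\to\hat T/W$ is \'etale at $t$, so the common kernel of the differentials of the class functions at $t$ is $(t-1)\fg$. By Lemma \ref{lem:cocycle}, every nonzero tangent vector moves some $f(r(y_0))$ or $f(r(y_1))$.
\end{proof}

\begin{lemma}\label{lem:residual}
Let $\pi'$ be good, and suppose its Hecke eigenvalues are congruent to those of $\pi$ at almost all split places. Then $r_{\pi'}$ is conjugate to a lift of $\bar r$.
\end{lemma}

\begin{proof}
Let $\bar r'$ be a reduction of $r_{\pi'}$. The representations $\ad\bar r$ and $\ad\bar r'$ of $\Gamma_F$ are isomorphic, by Brauer--Nesbitt. By Definition \ref{def:large}(i), a multiple of the isomorphism preserves the bracket. It then comes from an automorphism of $\hat G$ \cite{Steinberg}. This automorphism sends $t$ to a conjugate of $t$, so it is inner by Definition \ref{def:large}(ii). Finally, the extension from $\Gamma_F$ to $\Gamma_E$ is unique, since $H$ has trivial centraliser.
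\end{proof}

Put $n=\dim H^1(\Gamma_{E,\Sigma},\fg(1))$. By Lemma \ref{lem:cocycle} and Chebotarev's theorem, for each $N\geq1$ there is a set $Q_N$ of $n$ split places outside $\Sigma$ such that:
\begin{itemize}
\item $q_x\equiv1\pmod{3^N}$ and $\bar r(\Frob_x)=t$ for all $x\in Q_N$;
\item no nonzero class of $H^1(\Gamma_{E,\Sigma},\fg(1))$ is trivial at every $x\in Q_N$.
\end{itemize}

For $x\in S$ we choose a quotient $R_x$ of the local framed deformation ring as follows. By Propositions \ref{prop:BC} and \ref{prop:overF}(ii), the representations $r_{\pi'}$ of our weight, and of level $K_x$ at $x$, have only finitely many inertial and Hodge types at $x$. Let $R_x$ be the reduced $\cO$-flat quotient defined by these types. By \cite[Theorem A]{BeG}, which allows disconnected groups,
\[ \dim R_x\leq\begin{cases}1+28&\text{if }x\nmid3,\\ 1+28+12[E_x:\QQ_3]&\text{if }x\mid3.\end{cases} \]
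Let $R_v$ be the ring of unramified lifts at $v$. It is the completed local ring of the coset $\hat G\sigma$ at $\bar r(\gamma)$, so it is a power series ring in $28$ variables. It contains the functions $a$ and $B$, and $B\notin\varpi R_v$ by Lemma \ref{lem:cube}.

Let $R_N$ be the ring of deformations of $\bar r$ that are unramified outside $\Sigma\cup Q_N$ and satisfy these local conditions. Its version framed at $\Sigma$ is $R_N\mathbin{\widehat\otimes}\mathcal T$, where $\mathcal T$ is a power series ring over $\cO$ in $28|\Sigma|$ variables. The dual Selmer group vanishes by the choice of $Q_N$. So by the Greenberg--Wiles formula, as in \cite[\S3.2]{Kisin}, the framed ring is generated over $\widehat\bigotimes_{x\in\Sigma}R_x$ by
\[ \sum_{x\in Q_N}\dim H^0(E_x,\fg(1))-\sum_{x\mid\infty}\dim H^0(E_x,\fg)\ \leq\ 4n-12[E:\QQ] \]
elements. Here we use that an involution in $\hat G$ fixes a subspace of $\fg$ of dimension at least $12$.

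Let $R_\infty$ be the power series ring over $\widehat\bigotimes_{x\in\Sigma}R_x$ in $4n-12[E:\QQ]$ variables, and let $S_\infty$ be the power series ring over $\mathcal T$ in $4n$ variables. Then $R_\infty$ surjects onto each $R_N\mathbin{\widehat\otimes}\mathcal T$. Moreover $\dim R_\infty\leq\dim S_\infty$, and hence
\begin{equation}\label{eq:dim}
\dim R_\infty/(\varpi,B)\leq\dim S_\infty-2 .
\end{equation}

\subsection{Auxiliary level}
For $x\in Q_N$, let $\Delta_x$ be the maximal $3$-power quotient of the split maximal torus of $G$ over the residue field. Put $\Delta_N=\prod_x\Delta_x$. This is a product of $4n$ cyclic groups, each of order at least $3^N$. Replace $K_x$ by the kernel of the map from an Iwahori subgroup to $\Delta_x$. The invariants under this group in a representation of $G(E_x)$ are computed by the Jacquet module, and the split torus acts on them through commuting Hecke operators.

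Let $M_N$ be the resulting space of forms, localised at the eigenvalues of $\pi$ modulo $\varpi$ at split places outside $\Sigma\cup Q_N$, and at the character of the torus given by $t$ at each $x\in Q_N$. For $P$ as in \eqref{eq:EP}, let $M_N^P\subseteq M_N$ be the submodule of forms of level $P$ at $w$. It is saturated, and it is free over $\cO[\Delta_N]$ because $K_3$ is small.

An unramified principal series at $x$ whose parameter lifts $t$ is irreducible, since its parameter has trivial stabiliser in $W$ and no root takes the value $q_x$. Exactly one character of its Jacquet module lifts $t$. So the part of $M_N\otimes\Qtbar$ on which $\Delta_N$ acts trivially consists of forms coming from level $K$, each counted once. In particular the rank of $M_N$ over $\cO[\Delta_N]$ is bounded independently of $N$. By Lemma \ref{lem:residual}, the Steinberg eigenforms in this part form a finite list $\pi_1=\pi,\pi_2,\dots,\pi_m$, with multiplicities, which does not depend on $N$.

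Let $\TT_N$ be the $\cO$-algebra generated by the Hecke operators at split places outside $\Sigma\cup Q_N$, acting on the Steinberg part of $M_N\otimes\Qtbar$. By Lemma \ref{lem:residual}, Corollary \ref{cor:traces} and Chebotarev's theorem, the representations $r_{\pi'}$ give a surjection $R_N\to\TT_N$.

At $x\in Q_N$, the universal deformation is conjugate to a unique $\hat T$-valued lift of $\bar r|_{\Gamma_{E_x}}$, as in \cite[\S5]{BHKT}. Its restriction to inertia makes $R_N$ an $\cO[\Delta_N]$-algebra. This structure induces the natural action of $\Delta_N$ on forms. Indeed, by Proposition \ref{prop:overF}(i), the Galois and automorphic characters $W_{E_x}\to\hat T$ take $W$-conjugate values on each Frobenius element. Both values reduce to $t$, so they are equal; and Frobenius elements generate $W_{E_x}$.

Now apply Proposition \ref{prop:congruence} at this level. It shows that
\[ \eps=\tfrac13(h-T_v) \]
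is an endomorphism of $M_N$. It preserves each $M_N^P$, by saturation. On a good $\pi'$ its eigenvalue is $\eps(\pi')=\frac13\bigl(a(r_{\pi'}(\gamma))-a(s_v(\pi'))\bigr)$. Let $A_N=\TT_N[\eps]$, acting on the Steinberg part. By Theorem \ref{thm:weak} and \eqref{eq:cubic},
\begin{equation}\label{eq:relation}
\eps\,(B-3a\eps+3\eps^2)=0\quad\text{in }A_N .
\end{equation}
The algebras $\TT_N$ and $A_N$ have a bounded number of generators, and these lift to endomorphisms of $M_N$. By Cayley--Hamilton, both are generated as $\cO[\Delta_N]$-modules by a bounded number of elements.

We do not know that the Steinberg part of $M_N$ is free over $\cO[\Delta_N]$, so we patch a trace in place of a module. For $y\in A_N$, choose a lift $\tilde y$ which is a polynomial in $\eps$ and the Hecke operators, and put
\[ \tau_N(y)=\sum_P(-1)^{d(P)}\tr_{\cO[\Delta_N]}\bigl(\tilde y\mid M_N^P\bigr)\in\cO[\Delta_N]. \]
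By \eqref{eq:EP}, the value of $\tau_N(y)$ at a character $\psi$ of $\Delta_N$ is the trace of $y$ on the $\psi$-eigenspace of the Steinberg part. So $\tau_N$ is well defined and $\cO[\Delta_N]$-linear. In particular, the augmentation of $\tau_N(\eps^j)$ is $\sum_{i=1}^m\eps(\pi_i)^j$.

\subsection{Patching}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Split places are covered by Theorem \ref{thm:weak}, so it remains to treat our inert place $v$.

Tensor $\TT_N$, $A_N$ and $\tau_N$ with $\mathcal T$, and choose surjections $S_\infty\to\mathcal T[\Delta_N]$ in the usual way, by choosing generators of $\Delta_N$. The kernel lies in the $N$-th power of the maximal ideal of $S_\infty$. Modulo any fixed power of that ideal, and for $N$ large, the data
\[ R_\infty\twoheadrightarrow\TT_N\mathbin{\widehat\otimes}\mathcal T\longrightarrow A_N\mathbin{\widehat\otimes}\mathcal T,\qquad\eps,\qquad\tau_N \]
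fall into finitely many isomorphism classes. A diagonal argument gives finite $S_\infty$-algebras and ring homomorphisms
\[ R_\infty\twoheadrightarrow\TT_\infty\longrightarrow A_\infty, \]
the second of which is $S_\infty$-linear. It also gives an element $\eps\in A_\infty$ satisfying \eqref{eq:relation}, and an $S_\infty$-linear map $\tau_\infty:A_\infty\to S_\infty$. The constant term of $\tau_\infty(\eps^j)$ is $\sum_i\eps(\pi_i)^j$.

Localise at the height one prime $(\varpi)$ of $S_\infty$. By \eqref{eq:dim}, the finite $S_\infty$-module $\TT_\infty/(\varpi,B)$ vanishes there. So $B$ is a unit modulo $\varpi$ in the localisation of $A_\infty$. That ring is finite over a discrete valuation ring with uniformiser $\varpi$, so $B-3a\eps+3\eps^2$ is a unit in it. By \eqref{eq:relation}, $\eps$ is killed by a nonzero element of $S_\infty$.

Since $S_\infty$ is a domain, it follows that $\tau_\infty(\eps^j)=0$ for all $j\geq1$. Thus all power sums of $\eps(\pi_1),\dots,\eps(\pi_m)$ vanish, and so $\eps(\pi)=0$. By Lemma \ref{lem:cube}, this means that $r_\pi(\Frob_v)^{\mathrm{ss}}\sim s_v$.
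\end{proof}

\section{Examples with large image}\label{sect:examples}

We force the residual image to be large by prescribing a supercuspidal component, in the manner of Khare, Larsen and Savin \cite{KLS}.

\begin{proposition}\label{prop:examples}
For every $F/E$ and every split $w\nmid3$, there are infinitely many good $\pi$ for which $\bar r$ is large for every $\iota:\CC\to\Qtbar$.
\end{proposition}

\begin{proof}
In characteristic $3$, the module $\fg$ is simple and tilting, and $\Lambda^2\fg$ is tilting. So $H^1(\hat G,\fg)=0$, and $\Hom_{\hat G}(\Lambda^2\fg,\fg)$ is a line as in characteristic $0$. By \cite{CPSK,Avrunin}, the same holds for any group $H$ with
\begin{equation}\label{eq:lie}
[\hat G^\Phi,\hat G^\Phi]\subseteq H\subseteq\hat G^\Phi,
\end{equation}
where $\Phi$ is a Frobenius map and $|H|$ is sufficiently large. The other conditions of Definition \ref{def:large} also hold for such $H$.

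By \cite[Theorem 0.5]{LP}, there is a constructible family of proper closed subgroups of $\hat G_{\overline\FF_3}$ such that any finite subgroup contained in none of them has the form \eqref{eq:lie}. We may take the family to be stable under $\Aut(\hat G)$. Its members have at most $J$ connected components, for some $J$. Their intersections with $\hat T$ form a constructible family of subgroups of a torus, and so are finite in number. Choose a finite set $X$ of nontrivial characters of $\hat T$, containing the roots, such that each of these intersections other than $\hat T$ is killed by an element of $X$.

Let $c\in W$ be a Coxeter element. Its characteristic polynomial is $(Y^2-Y+1)(Y+1)^2$. For large distinct primes $p_1\equiv1\pmod 3$ and $p_2$, we can choose elements $\xi_i\in\hat T$ of order $p_i$ such that
\[ c(\xi_1)=\xi_1^{\zeta},\qquad c(\xi_2)=\xi_2^{-1}, \]
where $\zeta$ has order $6$ modulo $p_1$, and such that no element of $X$ kills $\xi=\xi_1\xi_2$. Let $S_0$ consist of $w$, the places above $3$, and the places ramified in $F$. Let $L$ be the compositum of the Galois extensions of $F$ of degree at most $J$ that are unramified at finite places outside $S_0$. This is a finite extension, unramified at $p_1$ and $p_2$. So there is a place $x\notin S_0$ of $E$ which splits completely in $L$, with $q_x\equiv\zeta\pmod{p_1}$ and $q_x\equiv-1\pmod{p_2}$.

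There is a tame parameter $W_{E_x}\to\Spin_8$ sending a generator of tame inertia to the lift of $\xi$ of odd order, and an arithmetic Frobenius to a lift of $c$. Its image in $\SO_8$ is discrete and defines a supercuspidal $L$-packet. The central character of this packet is trivial, because the parameter lifts to $\Spin_8$ \cite{Xu1}. Let $\pi_x$ be a constituent of the restriction to $G(E_x)$ of a member of the packet. It has trivial central character.

Apply the trace formula for $G$ with a matrix coefficient of $\pi_x$ at $x$, the Euler--Poincar\'e function at $w$, and a fixed level elsewhere, hyperspecial outside $S_0\cup\{x\}$. Let the weight tend to infinity away from the walls, through asymmetric weights with trivial central character. The central terms dominate. So there are infinitely many good $\pi$ with the given component at $x$ and unramified outside $S_0\cup\{x\}$.

Take such a $\pi$, and a place of $F$ above $x$. By local--global compatibility, and up to $\Aut(\hat G)$, the image of inertia under $\bar r$ is generated by $\xi$, and Frobenius maps to a lift of $c^{\pm1}$. Suppose that $\bar r(\Gamma_F)$ lies in a member $\mathcal K$ of our family. By the choice of $X$, the group $\mathcal K^0$ contains the maximal torus through $\xi$. So the map $\Gamma_F\to\pi_0(\mathcal K)$ is unramified outside $S_0$, and hence is trivial on Frobenius above $x$. The Weyl group of $\mathcal K^0$ therefore contains a Coxeter element. But the only proper root subsystem of $D_4$ of rank $4$ is $4A_1$, whose Weyl group has no element of order $6$. So $\mathcal K=\hat G$, a contradiction.

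Thus $\bar r(\Gamma_F)$ has the form \eqref{eq:lie}, and its order is divisible by the large prime $p_1$. The subgroup $\bar r(\Gamma_{F(\mu_{3^\infty})})$ contains its derived group, so it also has this form. Hence $\bar r$ is large.
\end{proof}

\begin{thebibliography}{BLGGT14}

\bibitem[Art13]{Arthur} J.~Arthur, \emph{The endoscopic classification of representations: orthogonal and symplectic groups}, AMS Colloq. Publ. \textbf{61}, 2013.

\bibitem[Avr81]{Avrunin} G.~Avrunin, \emph{Generic cohomology for twisted groups}, Trans. Amer. Math. Soc. \textbf{268} (1981).

\bibitem[BLGGT14]{BLGGT} T.~Barnet-Lamb, T.~Gee, D.~Geraghty and R.~Taylor, \emph{Potential automorphy and change of weight}, Ann. of Math. \textbf{179} (2014).

\bibitem[BC11]{BC} J.~Bella\"iche and G.~Chenevier, \emph{The sign of Galois representations attached to automorphic forms for unitary groups}, Compos. Math. \textbf{147} (2011).

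\bibitem[BeG19]{BeG} R.~Bellovin and T.~Gee, \emph{$G$-valued local deformation rings and global lifts}, Algebra Number Theory \textbf{13} (2019).

\bibitem[BHKT19]{BHKT} G.~B\"ockle, M.~Harris, C.~Khare and J.~Thorne, \emph{$\hat G$-local systems on smooth projective curves are potentially automorphic}, Acta Math. \textbf{223} (2019).

\bibitem[Bor79]{Borel} A.~Borel, \emph{Automorphic $L$-functions}, Proc. Sympos. Pure Math. \textbf{33}, part 2, 1979.

\bibitem[BG14]{BG} K.~Buzzard and T.~Gee, \emph{The conjectural connections between automorphic representations and Galois representations}, London Math. Soc. Lecture Note Ser. \textbf{414}, 2014, 135--187.

\bibitem[Car12]{Car1} A.~Caraiani, \emph{Local-global compatibility and the action of monodromy on nearby cycles}, Duke Math. J. \textbf{161} (2012).

\bibitem[Car14]{Car2} A.~Caraiani, \emph{Monodromy and local-global compatibility for $l=p$}, Algebra Number Theory \textbf{8} (2014).

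\bibitem[Cay94]{Carayol} H.~Carayol, \emph{Formes modulaires et repr\'esentations galoisiennes \`a valeurs dans un anneau local complet}, Contemp. Math. \textbf{165}, 1994.

\bibitem[CG25]{CG} G.~Chenevier and W.~T.~Gan, \emph{Triality and functoriality}, arXiv:2510.21169.

\bibitem[CPSK77]{CPSK} E.~Cline, B.~Parshall, L.~Scott and W.~van der Kallen, \emph{Rational and generic cohomology}, Invent. Math. \textbf{39} (1977).

\bibitem[DLP19]{DLP} L.~Demb\'el\'e, D.~Loeffler and A.~Pacetti, \emph{Non-paritious Hilbert modular forms}, Math. Z. \textbf{292} (2019).

\bibitem[Fen24]{Feng} T.~Feng, \emph{Smith theory and cyclic base change functoriality}, Forum Math. Pi \textbf{12} (2024).

\bibitem[Gro99]{Gross} B.~Gross, \emph{Algebraic modular forms}, Israel J. Math. \textbf{113} (1999).

\bibitem[KLS08]{KLS} C.~Khare, M.~Larsen and G.~Savin, \emph{Functoriality and the inverse Galois problem}, Compos. Math. \textbf{144} (2008).

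\bibitem[Kis09]{Kisin} M.~Kisin, \emph{Moduli of finite flat group schemes, and modularity}, Ann. of Math. \textbf{170} (2009).

\bibitem[Kot88]{Kottwitz} R.~Kottwitz, \emph{Tamagawa numbers}, Ann. of Math. \textbf{127} (1988).

\bibitem[KS23]{KS1} A.~Kret and S.~W.~Shin, \emph{Galois representations for general symplectic groups}, J. Eur. Math. Soc. \textbf{25} (2023).

\bibitem[KS24]{KS2} A.~Kret and S.~W.~Shin, \emph{Galois representations for even general special orthogonal groups}, J. Inst. Math. Jussieu \textbf{23} (2024); arXiv:2010.08408.

\bibitem[Lab99]{Labesse} J.-P.~Labesse, \emph{Cohomologie, stabilisation et changement de base}, Ast\'erisque \textbf{257} (1999).

\bibitem[LP11]{LP} M.~Larsen and R.~Pink, \emph{Finite subgroups of algebraic groups}, J. Amer. Math. Soc. \textbf{24} (2011).

\bibitem[Pat15]{Pat} S.~Patrikis, \emph{On the sign of regular algebraic polarizable automorphic representations}, Math. Ann. \textbf{362} (2015).

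\bibitem[SS97]{SS} J.~Saxl and G.~Seitz, \emph{Subgroups of algebraic groups containing regular unipotent elements}, J. London Math. Soc. \textbf{55} (1997).

\bibitem[Ste61]{Steinberg} R.~Steinberg, \emph{Automorphisms of classical Lie algebras}, Pacific J. Math. \textbf{11} (1961).

\bibitem[Ta\"i19]{Taibi} O.~Ta\"ibi, \emph{Arthur's multiplicity formula for certain inner forms of special orthogonal and symplectic groups}, J. Eur. Math. Soc. \textbf{21} (2019).

\bibitem[TW95]{TW} R.~Taylor and A.~Wiles, \emph{Ring-theoretic properties of certain Hecke algebras}, Ann. of Math. \textbf{141} (1995).

\bibitem[TV16]{TV} D.~Treumann and A.~Venkatesh, \emph{Functoriality, Smith theory, and the Brauer homomorphism}, Ann. of Math. \textbf{183} (2016).

\bibitem[Xu16]{Xu1} B.~Xu, \emph{On a lifting problem of $L$-packets}, Compos. Math. \textbf{152} (2016).

\bibitem[Xu17]{Xu2} B.~Xu, \emph{On the cuspidal support of discrete series for $p$-adic quasisplit $\operatorname{Sp}(N)$ and $\operatorname{SO}(N)$}, Manuscripta Math. \textbf{154} (2017).

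\end{thebibliography}
\end{document}
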